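# The optimal bound for the flat part of the Hodge bundle, and Xiao's conjecture in genus at most six

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $f:S\to B$ be a non-isotrivial fibration of a complex projective surface, with fibres of genus $g\ge2$, and let $q_f=q(S)-g(B)$. By Fujita's theorem, $f_*\omega_{S/B}$ is the sum of an ample bundle and a unitary flat bundle. The rank $u_f$ of the flat bundle satisfies $q_f\le u_f$. The modified Xiao conjecture states that
$$q_f\le g/2+1 .$$

**Known results.**

- Xiao [Xi] proved $q_f\le(5g+1)/6$ in 1987, and Chen, Lu and Zuo [CLZ] extended this to $u_f$. To my knowledge it has remained the best bound in terms of $g$ alone.
- Barja, González-Alonso and Naranjo [BGN] proved $q_f\le g-c_f$, where $c_f$ is the Clifford index of the general fibre. Favale, Naranjo and Pirola [FNP] proved $q_f\le g-d+3$ for plane curves of degree $d\ge5$. González-Alonso, Stoppino and Torelli [GST] extended both bounds to $u_f$, and asked for the correct bound on $u_f$ when $c_f$ is not maximal.
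- The conjecture holds for $g\le4$, for maximal $c_f$, for plane quintics, and for hyperelliptic or bielliptic fibres [Cai]. Equality occurs in the examples of [Pi] and [AP].
- Its analogue for $u_f$ is false [CD, Lu].

**New results.**

**Theorem A.** *Every non-isotrivial fibration of genus $g\geq 2$ satisfies*
$$q_f\le u_f\le \tfrac23 g+1 .$$
*For every $g\ge4$ with $g\equiv1\pmod 3$, there is one with $u_f=\lfloor \frac23g+1\rfloor$.*

**Theorem B.** *If $g\ge5$, then $u_f\le g-2$. Consequently the modified Xiao conjecture holds for $g\le6$.*

The examples in Theorem A are cyclic covers of the kind studied in [CD, Lu]; the upper bound is what is new. They include one with $(g,u_f)=(7,5)$, so genus $7$ is exactly where the unitary analogue of the conjecture first fails. I do not prove the conjecture for $g\ge7$. The examples show that improving the coefficient $2/3$ for $q_f$ requires more than flatness.

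Theorem A improves the bound of [FNP] for all $d\ge8$. It also shows that a curve in $\mathcal A_g$ of unitary rank greater than $\frac23g+1$ is not generically contained in the Torelli locus. The thresholds in [CLZ] were $(5g+1)/6$ for arbitrary curves and $(4g+2)/5$ for Shimura curves.

Theorem B gives a computer-free proof that there are no Shimura–Teichmüller curves in genus $g\ge5$ [Mö, AN]. I recall that O. Martin has announced in talks a proof of the conjecture for trigonal fibrations, which would overlap with the $q_f$ part of Theorem B. I have not seen that proof and do not use it.

**Method.** We study $E=\Omega^1_S|_C$ on a general fibre $C$. If $E$ is semistable, we combine Castelnuovo's method with an enumerative argument in the spirit of [CM]. If $E$ is unstable, its destabilising subbundle defines a foliation. Differentiating flat forms repeatedly along the leaves then restricts their vanishing orders at the points where the foliation is tangent to $C$.

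## 2. Preliminaries

Let $f:X\to B$ now be a smooth non-isotrivial family of genus $g$ curves over an algebraic curve, with étale coordinate $t$. Over a small disc $\Delta\subset B$, let $V$ be the space of sections of $R^1f_*\mathbb C$ that have type $(1,0)$ at every point. Put
$$u=\dim V,\qquad a=g-u .$$
By analytic continuation, $u$ does not depend on $\Delta$. It is unchanged by shrinking $B$ or by finite base change. We have $u_f\le u$, with equality for semistable fibrations [GST, §2.1]. So the inequality to prove is
$$g\le 3a+3. \tag{1}$$

We make algebraic constructions on the geometric generic fibre. After a base change and shrinking, they extend over $B$, with all relevant degrees, multiplicities and cohomology dimensions constant. We write $C$ for the generic or a general fibre, and $K$ for its canonical bundle. Line bundles are written additively.

The bundle $E=\Omega^1_X|_C$ is an extension
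$$0\to\mathcal O_C\xrightarrow{dt}E\to K\to0 .$$
Every $\omega\in V$ lifts to a closed holomorphic form $\tilde\omega$ on $f^{-1}(\Delta)$, unique up to $c(t)dt$ (see [PT]). Indeed, integrate $\omega$ along the fibres starting from a section. The resulting multivalued function has constant periods, so its differential is single valued. Therefore
$$w:=h^0(E)\ge g-a+1. \tag{2}$$

**Lemma 1.** *If $j$ independent elements of $V$ have closed lifts whose pairwise wedge products vanish, then $j\le(g+1)/2$.*

*Proof.* Assume $j\ge2$. By the tubular Castelnuovo–de Franchis theorem of [GST], after shrinking $\Delta$ such forms are pulled back from a fixed projective curve, which has genus at least $j$. The fibres map to it with degree at least $2$, since $f$ is not isotrivial. Apply Riemann–Hurwitz. ∎

**Covers.** Let $\pi:C\to Y$ be a cover of degree $\delta\ge2$, defined in the family, and let $\gamma=g(Y)$. Let $V_Y$ and $E_Y$ be the objects attached to the family of curves $Y$. The trace of differential forms gives decompositions
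$$V=\pi^*V_Y\oplus V^0,\qquad \pi_*E=E_Y\oplus E^0 .$$
Every element of $V^0$ has a unique closed lift of trace zero. Hence $u\le\gamma+h^0(E^0)$.

By relative duality, the pairing $\operatorname{tr}(\alpha\wedge\beta)$ on $\pi_*E$, with values in $K_Y$, is perfect. The two summands are orthogonal. So $E^0$ has rank $2\delta-2$ and carries a $K_Y$-valued symplectic form.

**Lemma 2.** *If $\delta=2$, then $u\le\max\{2\gamma+1,\ \gamma+(g+1)/2\}$.*

*Proof.* Here $\det E^0=K_Y$. Suppose $E^0$ is generically generated by its sections. Saturating a section presents it as an extension of effective line bundles $N$ and $K_Y-N$, so Clifford's theorem gives $h^0(E^0)\le\gamma+1$. Otherwise the traceless lifts are pointwise proportional, and Lemma 1 applies to $V^0$. ∎

**Lemma 3.** *If $N$ is a line bundle of nonzero degree defined in the family, then $dt$ is not in the image of $H^0(N)\otimes H^0(E(-N))\to H^0(E)$.*

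*Proof.* The Atiyah class of $N$ on $X$ restricts to a class $\tau\in H^1(E)$. The class $\tau\wedge dt\in H^1(K)$ is nonzero because $\deg N\ne0$.

A section $s$ of $N$ extends to nearby fibres, and the differentials of its local expressions show that $s\tau=0$ in $H^1(E(N))$. Hence $\tau\wedge s\beta=0$ for every $\beta\in H^0(E(-N))$. ∎

## 3. Line subbundles of large degree

**Proposition 4.** *Let $F$ be a rank two bundle on a curve of genus $g$, with $\deg F\le2g-2$ and $h^0(F)>0$. Then $F$ has a line subbundle of degree at least $h^0(F)-2$.*

*Proof.* Put $n=h^0(F)-2$ and $\chi=\chi(F)\le0$. We may assume $n\ge1$. Suppose that no nonzero section vanishes on an effective divisor of degree $n$.

On the symmetric product $C^{(n)}$, the trivial bundle with fibre $H^0(F)$ is then a subbundle of the tautological bundle $F^{[n]}$, whose fibre at $D$ is $H^0(F|_D)$. The quotient has rank $n-2$. So $n\geq2$ and $c_{n-1}(F^{[n]})=c_n(F^{[n]})=0$.

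Let $x,\theta$ be the usual classes on $C^{(n)}$. Filter $F$ by line bundles and apply [ACGH, VIII.2]. This gives
$$c(F^{[n]})=(1-x)^{2n-\chi}\exp\frac{2\theta}{1-x},\qquad \int\theta^ix^{n-i}=i!\binom gi .$$
Thus $\phi_m=\int c_m(F^{[n]})x^{n-m}$ is the coefficient of $z^m$ in
$$\Phi(z)=(1-z)^p(1+z)^g,\qquad p=2n-\chi-g .$$
The identity $(1-z^2)\Phi'=(g-p-(g+p)z)\Phi$ gives
$$(m+1)\phi_{m+1}=(g-p)\phi_m-(g+p-m+1)\phi_{m-1}.$$
Since $g+p\ge2n$, the vanishing $\phi_n=\phi_{n-1}=0$ propagates down to $\phi_0=0$. But $\phi_0=1$. ∎

From now on, $L\subset E$ is a line subbundle of maximal degree and $M=E/L=K-L$. Put
$$e=\deg L,\quad \lambda=h^0(L),\quad k=\deg M,\quad r=h^0(M)-1 .$$
Riemann–Roch, (2) and Proposition 4 give
$$w\le h^0(L)+h^0(M)=2\lambda+g-1-e, \tag{3}$$
$$k-2r=e+2-2\lambda\le a,\qquad e\ge g-a-1. \tag{4}$$
The first inequality in (4) is the Clifford bound of [BGN]. We will also use the following splitting criterion.

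**(S)** *If $k-2r=a$ and $H^0(M)^{\otimes2}\to H^0(2M)$ is onto, then $E=L\oplus M$.*

Indeed, equality then holds in (3), so all sections of $M$ lift to $E$. The extension class in $H^1(L-M)=H^0(2M)^*$ therefore annihilates all products of sections of $M$.

We prove (1) by induction on $g$. In §§4–6, suppose for a contradiction that $g\ge3a+4$, that is, $u\ge(2g+4)/3$.

## 4. The semistable case: $e\le g-1$

By (4), $2\lambda\ge g-2a+1\ge5$. Let $N$ be the moving part of $L$, and put $e_0=\deg N$. Let $\pi:C\to Y$ be the map to the normalisation of the image of $|N|$. Let $\delta=\deg\pi$ and $\gamma=g(Y)$.

### 4.1. The case $\delta=1$

Let $D=p_1+\dots+p_{e_0}$ be the divisor of a general section $s$ of $N$. By the uniform position theorem [ACGH, III.1], monodromy acts on $D$ as the full symmetric group. Moreover, any $\lambda-1$ points of $D$ impose independent conditions on $|N|$.

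For $F=E$ or $E(N)$, let $\sigma_i(F)\in\{0,1,2\}$ be the rank at $p_i$ of the sections of $F$ vanishing at $p_1,\dots,p_{i-1}$. This does not depend on the ordering, and it is non-increasing in $i$. It has three further properties.

- We have $\sigma_1(E)=2$, because $dt$ vanishes nowhere and $w\ge2$.
- We have $\sigma_{e_0}(E(N))=0$. Indeed, suppose $\beta\in H^0(E(N))$ vanishes on $D-p$. For every $\alpha\in H^0(E)$, the form $\alpha\wedge\beta/s$ has at most one simple pole, hence none. So $\beta(p)=0$.
- We have $\sigma_{i+\lambda-2}(E(N))\ge\sigma_i(E)$ whenever $i+\lambda-2\le e_0$. To see this, multiply by a section of $N$ that vanishes at $\lambda-2$ further points of $D$ but not at the point of evaluation.

So, for $j=1,2$, the number of indices with $\sigma_i\ge j$ grows by at least $\lambda-2$ on passing from $E$ to $E(N)$. Summing gives
$$h^0(E(N))-w\ge w-h^0(E(-N))+2(\lambda-2).$$
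Serre duality gives $h^0(E(N))=2e_0+h^0(E(-N))$. Applying Proposition 4 to $E(-N)$, we obtain
$$e+2\ge e_0+h^0(E(-N))\ge w+\lambda-2 .$$
Combined with (3), this yields $3w\le e+g+7\le2g+6$. By (2), $g\le3a+3$, a contradiction.

### 4.2. The case $\delta\ge2$

Write $N=\pi^*N_Y$, so that $h^0(N_Y)=\lambda$. If $e_0\ge4(\lambda-1)$, then (4) gives $2a\ge e\ge g-a-1$, a contradiction. Hence $\delta\le3$, and $N_Y$ is nonspecial by Clifford's theorem. Thus $e_0=\delta(\lambda-1+\gamma)$, and (4) gives $a\ge\delta\gamma$.

If $\delta=2$, Lemma 2 now gives $g\le3a+1$, a contradiction.

Let $\delta=3$. Finite pullback preserves semistability, and $E$ is semistable of slope $g-1$. By adjunction, $\mu_{\max}(E^0)\le(g-1)/3$. By self-duality, every Harder–Narasimhan factor $G$ of $E^0$ satisfies
$$|\mu(G)+1-\gamma|\le(g+2)/3-\gamma .$$
It also satisfies
$$h^0(G)+h^1(G)\le\operatorname{rk}G\cdot\max\{\gamma+1,\ |\mu(G)+1-\gamma|\}.$$
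For $0\le\mu(G)\le2\gamma-2$, this follows from Clifford's inequality $h^0(G)\le\frac12\deg G+\operatorname{rk}G$ for semistable bundles [BrGN, Theorem 2.1]. For other slopes, one of the two cohomology groups vanishes.

Since $E^0$ has rank $4$ and $\chi(E^0)=0$, we get
$$u\le\gamma+h^0(E^0)\le\max\{3\gamma+2,\ (2g+4)/3-\gamma\}.$$
If $u\le3\gamma+2$, then $g\le2a+2$, a contradiction. So $\gamma=0$ and equality holds throughout. Then $E^0=\mathcal O(j)^2\oplus\mathcal O(-j-2)^2$ with $3j=g-1$.

Thus there are two independent maps from $\pi^*\mathcal O(j)$ to the semistable bundle $E$ of the same slope. They give $E\cong\pi^*\mathcal O(j)^{\oplus2}$, contradicting Lemma 3.

## 5. The unstable case: differentiating along the leaves

This section, and Lemmas 7–9 below, use only the hypotheses $e\ge g$ and $u>(g+1)/2$. Then $k\le g-2$ and $\lambda\ge r+2$.

### 5.1. The foliation

The subbundle $L\subset\Omega_X^1$ defines a foliation. Since $\deg L>0$, the image of $dt$ in $M$ is nonzero. Let $R=\sum m_pp$ be its divisor. We identify $M=\mathcal O(R)$ and $L=K-R$. We may assume that the points $p$ are disjoint sections of $f$.

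Let $\partial$ be the rational vector field tangent to the foliation with $\partial t=1$. Contraction with $\partial$ is the map $E\to\mathcal O(R)$.

If $r=0$, then each $\tilde\omega(\partial)$ depends only on $t$. The forms $\tilde\omega-\tilde\omega(\partial)dt$ are then closed and lie in $L$, contradicting Lemma 1. So $r\ge1$. Write
$$R=R_0+Z,\qquad b=\deg Z,$$
where $Z$ is the base divisor of $|R|$.

Put $\varepsilon_p=m_p+1$. Near $p$, a submersive first integral $x$ of the foliation has $x_t\neq0$, and its derivative along the fibre vanishes to order $m_p$. After reparametrising $x$ and choosing a suitable fibre coordinate $s$, we have
$$x=t+s^{\varepsilon_p},\qquad \partial=\partial_t-\frac{1}{\varepsilon_ps^{m_p}}\partial_s. \tag{5}$$

For a meromorphic relative form $\omega$, let $\hat\omega$ be its lift with $\hat\omega(\partial)=0$. Define $\nabla\omega$ by $d\hat\omega=dt\wedge\nabla\omega$. This is Bott's partial connection. It maps $H^0(L)$ to $H^0(K)$ and satisfies
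$$\nabla(y\omega)=y\nabla\omega+(\partial y)\omega,\qquad \nabla(d_C\varphi)=d_C(\partial\varphi),$$
where $d_C$ is the differential along the fibres.

From now on we extend the scalars of $V$ to meromorphic functions of $t\in\Delta$. Dimensions and vanishing orders are then those on a general fibre. We write $V(-G)$ for the forms in $V$ that vanish on $G$.

Let $\omega=\sum c_i(t)\omega_i$ with the $\omega_i$ flat. Using local primitives of the $\tilde\omega_i$, we find
$$\nabla\omega=\sum c_i'\omega_i+d_Ch_\omega,\qquad h_\omega=\sum c_i\,\tilde\omega_i(\partial)\in H^0(R)=H^0(R_0). \tag{6}$$
By (5), $h_\omega$ has a pole of order $m_p-\operatorname{ord}_p\omega$ at $p$ when this number is positive, and is regular at $p$ otherwise. So $h_\omega$ is constant on fibres exactly when $\omega\in V(-R)$. It follows that
$$V=V(-Z),\qquad \dim V/V(-R)\le r,\qquad \nabla V(-R)\subset V. \tag{7}$$
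Also by (5),
$$\operatorname{ord}_p\omega\ge\varepsilon_p\ \Longrightarrow\ \operatorname{ord}_p\nabla\omega=\operatorname{ord}_p\omega-\varepsilon_p. \tag{8}$$

### 5.2. The main inequality

Let $T=\sum_{p\in\operatorname{supp}R_0}\varepsilon_pp$ and $Z_i=Z+iT$. Let $Z'$ be the part of $Z$ supported on $\operatorname{supp}R_0$.

**Lemma 5.** *For all $i\ge0$,*
$$V(-Z_i+Z')=V(-Z_i),\qquad \dim V(-Z_i)/V(-Z_i-R_0)\le r .$$

*Proof.* The case $i=0$ is (7). Assume the statement for $i$, and let $\omega\in V(-Z_{i+1}+Z')$. Then $\omega\in V(-R)$. By (7) and (8),
$$\nabla\omega\in V(-Z_i+Z')=V(-Z_i).$$
Applying (8) again gives $\omega\in V(-Z_{i+1})$.

By (8), $\nabla$ also induces an injection
$$V(-Z_{i+1})/V(-Z_{i+1}-R_0)\hookrightarrow V(-Z_i)/V(-Z_i-R_0).$$
It is linear, because $\nabla(c\omega)-c\nabla\omega=c'\omega$ lies in $V(-Z_i-R_0)$. ∎

Write $n^+=\max(n,0)$. For a line bundle $P$, put
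$$\rho(P)=h^0(P)-h^0(P-R_0),\qquad \Psi(P)=\sum_{i\ge0}\big(\rho(P-2iR_0)-r\big)^+ .$$
The number $\rho(P)$ is the rank of restriction to a general member of the base-point-free system $|R_0|$. So $\rho(P')\le\rho(P)$ whenever $P-P'$ is effective. Since $h^0(P)=\sum_{j\ge0}\rho(P-jR_0)$, in that case we also have
$$0\le\Psi(P)-\Psi(P')\le h^0(P)-h^0(P'). \tag{9}$$

**Proposition 6.** $a\ge b+\Psi(K-Z)\ge\Psi(K)$.

*Proof.* Put $\operatorname{def}(G)=h^0(K-G)-\dim V(-G)$. This is nonnegative and non-increasing in the effective divisor $G$. We show that $\operatorname{def}(Z_i)\ge\Psi(K-Z_i)$, by descending induction on $i$. This is clear for large $i$.

Let $G=Z_{i+1}-Z'=Z_i+R_0+(R_0)_{\rm red}$, so that $Z_i+R_0\le G\le Z_i+2R_0$. Lemma 5, the induction hypothesis and (9) give
$$\begin{aligned}
\operatorname{def}(G)&=\operatorname{def}(Z_{i+1})+h^0(K-G)-h^0(K-Z_{i+1})\\
&\ge\Psi(K-G)\ge\Psi(K-Z_i-2R_0).
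\end{aligned}$$
The second part of Lemma 5 then gives
$$\operatorname{def}(Z_i)\ge(\rho(K-Z_i)-r)^++\operatorname{def}(G)\ge\Psi(K-Z_i).$$
Finally, $h^0(Z)=1$, so $h^0(K-Z)=g-b$ and $a=b+\operatorname{def}(Z)$. This proves the first inequality. The second follows from (9). ∎

## 6. The unstable case: conclusion

Let $\pi:C\to Y$, of degree $\delta$, be the map to the normalisation of the image of $|R_0|$.

### 6.1. The case $\delta=1$

Here $r\ge2$. Put $n_j=\rho(K-(j-1)R_0)$ for $j\geq1$, and let $m$ be the last index with $n_m>0$. Then
$$\sum n_j=g,\qquad n_j\le n_1=\deg R_0-r,\qquad \sum_{j\ge2}n_j\ge\lambda\ge r+2 .$$
When $n_{j+1}>0$, Castelnuovo's uniform position argument gives $n_j\ge\min\{\deg R_0,\ n_{j+1}+r-1\}$. Hence
$$n_j\ge n_{j+1}+r-1\qquad(j<m).$$
By Proposition 6,
$$g-3a\le\sum_{j\text{ odd}}\tau_j,\qquad \tau_j=n_j+n_{j+1}-3(n_j-r)^+ .$$
For $j<m$ we have $\tau_j\le r+2-n_{j+1}$. In particular, $\tau_j\le0$ for $j\le m-4$, and $\tau_j<0$ for $j\le m-5$. There are three cases.

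- If $m=2$, then $\tau_1\le0$.
- If $m$ is odd, then $\tau_m+\tau_{m-2}\le n_m+r+2-n_{m-1}\le3$.
- If $m\ge4$ is even, then $\tau_{m-1}+\tau_{m-3}\le2r+4-n_m-n_{m-2}\le4$.

So $g-3a\ge4$ forces
$$m=4,\quad (n_1,n_2,n_3,n_4)=(3r-2,\,2r-1,\,r,\,1),\quad g=6r-2,\quad a=2r-2 .$$
Then $\deg R_0=4r-2$, and (4) gives $b=0$ and $k-2r=a$. The bundle $K-3M$ has degree zero and a section. Hence $L=2M$ and $h^0(2M)=3r$.

By uniform position, products of sections of $M$ span a space of dimension at least $(r+1)+(2r-1)=3r$. So (S) gives $E=M^{\otimes2}\oplus M$. Moreover $H^0(M)\otimes H^0(E(-M))\to H^0(E)$ is onto, contradicting Lemma 3.

### 6.2. The case $\delta\ge2$, when the foliation descends

Choose a general $y\in H^0(R)$. Let $Y'$ be the intermediate curve obtained by adjoining $\partial y$ to the function field of $Y$.

In the coordinates $(y,t)$ we have $\partial=\partial_t+(\partial y)\partial_y$. Derivations extend uniquely to algebraic extensions, so $\partial$ preserves the function field of $Y'$. In fact this is the smallest $\partial$-stable field containing that of $Y$. Let $g'=g(Y')$ and $u'=\dim V_{Y'}$.

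**Lemma 7.** *If $Y'\ne C$, then $u\le u'+(g-g')/2$.*

*Proof.* Form $V^0$ for the cover $C\to Y'$. Let $\tilde\omega$ be the traceless closed lift of a flat element of $V^0$. The function $\tilde\omega(\partial)\in H^0(R)$ is pulled back from $Y'$. It has trace zero because $\partial$ descends. So it vanishes.

Thus $V^0\subset H^0(K-R)$, and near $p$ the form $\tilde\omega$ equals $\psi(x)dx$. By (5), on a fixed fibre every nonzero element of $V^0$ has order $\equiv-1\pmod{\varepsilon_p}$ at $p$.

At a point $p$ of $R_0$, the function $y$ has a pole of order between $1$ and $\varepsilon_p-1$. Hence $V^0\cap yV^0=0$. Both spaces consist of traceless holomorphic forms, so $2\dim V^0\le g-g'$. ∎

Suppose $Y'\ne C$. If $g'\le3$, then $u'\le\frac23g'+1$ trivially. The same holds by induction if the family $Y'$ is non-isotrivial. In either case, Lemma 7 gives (1).

Otherwise we may assume that the family $Y'$ is constant, with $g'\ge4$. The foliation is not the fibration $X\to Y'$. If it were, every function on $Y'$ would have order divisible by $\varepsilon_p$ at $p$, and $y$ does not.

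So general holomorphic forms $\eta_1,\eta_2$ on $Y'$ give nonzero sections $\eta_i(\partial)\in H^0(R)$. Their ratio is $\eta_1/\eta_2$, which has degree at least $2(2g'-2)$ on $C$. Hence $4g'-4\le k\le g-2$. Lemma 7 now gives
$$u\le(g+g')/2\le(5g+2)/8,$$
which again implies (1).

### 6.3. The case $\delta\ge2$ and $Y'=C$

**Lemma 8.** *In this case $Y=\mathbb P^1$.*

*Proof.* Write $R_0=\pi^*R_Y$. Contraction with $\partial$ maps $E_Y$ to $\pi_*\mathcal O(R)$ and sends $dt$ to $1$. It therefore induces a map
$$K_Y\to\pi_*\mathcal O(R)/\mathcal O(R_Y).$$
This map is injective because $\partial y$ is not a function on $Y$.

Since $H^0(R_Y)=H^0(R)$, the sections of the quotient inject into $H^1(R_Y)$. Hence $g(Y)\le h^0(K_Y-R_Y)$. If $g(Y)>0$, this is impossible because $K_Y$ has no base points. ∎

Thus $\mathcal O(R_0)=\pi^*\mathcal O(r)$. Now let $y$ denote a coordinate on $\mathbb P^1$. Then $z=\partial y$ generates the function field of $C$ over that of $\mathbb P^1$. Write
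$$\pi_*L=\bigoplus_{s=1}^\delta\mathcal O(l_s-1),\qquad \pi_*K=\bigoplus_{s=1}^\delta\mathcal O(\kappa_s-1),$$
with both sequences non-increasing.

The inclusion $(\pi_*L)(r)=\pi_*(K-Z)\subset\pi_*K$ has colength $b$. Hence
$$0\le\kappa_s-l_s-r\le b .$$
From $h^1(K)=1$ we get $\kappa_\delta=-1$. From $h^1(L)=r+1$ we then get $l_\delta=-r-1$ and $l_s\ge0$ for $s<\delta$. Therefore
$$g=b+(\delta-1)r+\sum_{s<\delta}l_s. \tag{10}$$

**Lemma 9.** *We have $l_{\delta-1}\le1$, and $l_s-l_{s+1}\le r+1+b$ for $s\le\delta-2$.*

*Proof.* It suffices to show that $\kappa_{s+1}\ge l-1$ whenever $s<\delta$ and $l=l_s\ge2$. Suppose not. Let $G$ be the sum of the first $s$ summands of $\pi_*K$. All the other summands have degree at most $l-3$. So $G$ is generically spanned by the first $s$ summands of $\pi_*L$, and hence by forms $\alpha$ with $\alpha,y\alpha,\dots,y^{l-1}\alpha\in H^0(L)$.

Fix such an $\alpha$ and a summand of $\pi_*K$ outside $G$. Let $P$ and $Q$ be the components of $\nabla\alpha$ and $z\alpha$ in that summand. For $0\le i\le l-1$, the form $\nabla(y^i\alpha)$ is holomorphic. So $y^iP+iy^{i-1}Q$ is a polynomial of degree at most $l-3$.

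The cases $i=0,1$ show that $P$ and $Q$ are polynomials. The case $i=l-1$ gives $yP+(l-1)Q=0$. The case $i=l-2$ then gives $P=0$, so $Q=0$.

Hence $G$ is generically stable under multiplication by $z$, and so under the whole function field of $C$. This is impossible, since $0<s<\delta$. ∎

Let $o(l)$ be the length of $[0,l]\cap\bigcup_{i\ge1}[(2i-1)r,2ir]$. Then $o(l)\ge\max\{0,(l-r)/2\}$, so
$$\psi(l):=l-3o(l)\le\min\{l,\ (3r-l)/2\}\le r .$$
We have $\rho(K-Z)=(\delta-1)r$. For $i\ge1$, the number $\rho(K-Z-2iR_0)$ is the sum over $s<\delta$ of the lengths of $[0,l_s]\cap[(2i-1)r,2ir]$. The term with $s=1$ is at most $r$. Proposition 6 therefore gives
$$a\ge b+(\delta-2)r+\sum_{s=2}^{\delta-1}o(l_s).$$
With (10), this becomes
$$g-3a\le-2b+(5-2\delta)r+l_1+\sum_{s=2}^{\delta-1}\psi(l_s).$$
We now apply Lemma 9.

- If $\delta=2$, then $\lambda=l_1\le1$, contrary to $\lambda\ge r+2$.
- If $\delta=3$, then $g-3a\le-2b-r+l_1+l_2\le3$.
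- If $\delta=4$, then $l_3\le1$ and $l_2\le r+2+b$. So
$$g-3a\le-2b-\tfrac32r+(l_1-l_2)+\tfrac12l_2+1\le3 .$$
- If $\delta\ge5$, bound $\psi(l_s)$ by $(3r-l_s)/2$ for $s=2,3$, by $1$ for $s=\delta-1$, and by $r$ otherwise. Then
$$g-3a\le-2b+(3-\delta)r+(l_1-l_2)+\tfrac12(l_2-l_3)+1<3 .$$

This completes the proof of (1).

## 7. Sharpness

Let $n=3m+3$ with $m\ge1$, and consider the curves
$$y^n=x(x-1)(x-t).$$
They have genus $g=3m+1$. The family is non-isotrivial, because the cross-ratio of the four branch points varies and a curve of genus at least $2$ has finitely many automorphisms.

A basis of holomorphic forms is given by the $x^i\,dx/y^j$ with $1\le j<n$ and $1\le i+1<3j/n$. For $j\ge2n/3$, there are no holomorphic forms with the conjugate character. So the whole corresponding eigenspace of $H^1$ has type $(1,0)$, and it is flat.

These eigenspaces have total dimension $2m+1=\lfloor\frac23g+1\rfloor$. A semistable model therefore attains the bound, and Theorem A is proved. ∎

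## 8. Proof of Theorem B

By (1), we need only exclude $a=1$ with $g=5$ or $6$.

**Step 1: reduction to trigonal curves.** By Lemma 2, $C$ is not hyperelliptic. By (4), $\lambda\ge2$ and $k\le g$. Also $r\ge1$: this follows from Riemann–Roch if $e\le g-1$, and from §5.1 otherwise. Clifford's theorem and (4) now give $k-2r=1$. So $(k,r)$ is $(5,2)$ or $(3,1)$.

In the first case, $|M|$ maps $C$ birationally onto a plane quintic, and the conics span the six-dimensional space $H^0(2M)$. By (S), $E=L\oplus M$. For $g=5$ this contradicts the maximality of $L$. For $g=6$ we have $L=M$, contradicting Lemma 3.

So $M$ is a base-point-free $g^1_3$, and $e\ge g$. Let $y$ be a function with polar divisor $R$. By Lemma 7, $\partial y$ is not a function of $(y,t)$. By (10) and Lemma 9, $(l_1,l_2)=(l,1)$, where $l=g-3\in\{2,3\}$. By (7) and a dimension count,
$$V(-R)=H^0(L)=\langle\alpha,y\alpha,\dots,y^{l-1}\alpha,\eta\rangle .$$

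The space $V$ has one more generator $\omega$, which we may take to be a combination of $y^l\alpha$ and $y\eta$. We have $d_Ch_\omega=c\,dy$ with $c\ne0$. In particular, $\omega$ vanishes at no point of $R$.

The form $\nabla(y^l\alpha)$ has trace zero over $\mathbb P^1$, since $\nabla\alpha$ and $(\partial y)\alpha=\nabla(y\alpha)-y\nabla\alpha$ do. The form $dy$ has nonzero trace. So, by (6), $\omega$ is not a multiple of $y^l\alpha$. After changing $\eta$, we may assume $\omega=y\eta$.

**Step 2: the differential equations.** Put $x=\eta/\alpha$ and $n=2l+1$. The canonical curve is a smooth divisor on the scroll of type $(l,1)$, with equation
$$F=f_0x^3+f_1x^2+f_2x+f_3=0,\qquad \deg f_i\le4-l+i(l-1).$$
Degrees, primes and coefficients $[\,\cdot\,]_j$ refer to the variable $y$. All coefficients depend on $t$, and we shrink $\Delta$ freely. Scale $F$ so that $\alpha=dy/F_x$. Since $y\eta$ vanishes at no point of $R$, we have $\deg f_3=n$.

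Since $\nabla H^0(L)\subset V$, there are polynomials $\Lambda,\mu,\sigma,q,A,\beta$ with
$$\nabla\alpha=(\Lambda x+\mu)\alpha,\qquad \nabla\eta=(\sigma x+q)\alpha,\qquad \partial y=Ax+\beta .$$
Here $A\neq0$, $\deg\sigma\le1$ and $\deg q\le l-1$. Put $d=\deg A$. The conditions $\nabla(y^i\alpha)\in V$ for $0\le i<l$ give
$$d\le4-l,\quad \deg\Lambda\le(d-1)^+,\quad \deg\beta\le2,\quad \deg\mu\le1,\quad [\mu]_1=-(l-1)[\beta]_2 .$$
The relation $\nabla(y\eta)\equiv cF_x\alpha\pmod V$ gives
$$3cf_0=A,\qquad \deg(2cf_1-\beta-y\sigma)\le1,\qquad \deg(cf_2-yq)\le l-1. \tag{11}$$

We have $\partial x=-\Lambda x^2+\nu x+q$, where $\nu=\sigma-\mu$. So $\partial$ extends to a vector field on $(x,y,t)$-space that is polynomial in $x,y$ and tangent to $F=0$. Write $\partial F=\Gamma F$; then $\Gamma$ has degree at most one in $x$. The form $dt\wedge\alpha$ is a Poincaré residue, and its Lie derivative gives $\nabla\alpha=(\operatorname{div}\partial-\Gamma)\alpha$. Hence
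$$\Gamma=(A'-3\Lambda)x+\Gamma_0,\qquad \Gamma_0=\beta'+\nu-\mu .$$
Set $f_{-1}=f_4=0$. Comparing coefficients of $x^{3-i}$ gives, for $0\le i\le3$,
$$\big(\partial_t+\beta\partial_y+(3-i)\nu-\Gamma_0\big)f_i+(4-i)qf_{i-1}+Af_{i+1}'+\big((i+1)\Lambda-A'\big)f_{i+1}=0. \tag{$E_i$}$$

**Step 3: leading coefficients.** By $(E_2)$ and (11), the polynomial
$$H=Af_3'+(3\Lambda-A')f_3$$
has degree at most $l+1<n-1$. This excludes $d=0$. It also shows that $\varrho:=[\Lambda]_{d-1}/[A]_d$ equals $(d-n)/3$. The possibilities are
$$(l,d,\varrho)=(2,2,-1),\quad(2,1,-\tfrac43),\quad(3,1,-2).$$

The coefficient of $y^{n+1}$ in $(E_3)$ gives $[\sigma]_1=[\beta]_2$. By (11), $c[f_1]_2=[\beta]_2$. We may assume that these all vanish:

- If $l+d=4$, replacing $x$ by $x+\xi(t)y^{l-2}$ for a suitable $\xi$ preserves the set-up and makes $[f_1]_2=0$.
- If $(l,d)=(2,1)$, the coefficient of $y^3$ in $(E_1)$ is $[\sigma]_1[f_1]_2=[\beta]_2^2/c$, so it forces $[\beta]_2=0$.

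Thus $\deg f_1\le1$ and $\deg\beta\le 1$, and $\nu,\Gamma_0$ are independent of $y$. A $t$-dependent affine change of $y$ now makes $\beta=0$.

By (11), the coefficient of $y^{l+d-1}$ in $(E_1)$ is $(1+l+2\varrho-d)[A]_d[f_2]_l$. The first factor is nonzero in all three cases. Hence $\deg f_2\le l-1$ and $\deg q\le l-2$.

Now $(E_2)$ gives $\deg H\le l-1$, and $(E_3)$ gives $\deg(\partial_tf_3-\Gamma_0f_3)\le n-4$. After a constant translation of $y$, it follows that $f_3$ is proportional to
$$y^n+c_1y^{n-2}+c_2y^{n-3}+\cdots,$$
with $c_1,c_2$ independent of $t$.

**Step 4: the contradiction.** We claim that $A$ has a root $y_0$, independent of $t$, which is either double or satisfies
$$i\Lambda(y_0)\ne A'(y_0)\qquad(i=1,2,3). \tag{12}$$

If $d=1$, then $[H]_{n-1}=0$ gives $A(0)=0$. Since $\Lambda/A'=\varrho<0$, the root $0$ satisfies (12).

If $d=2$, write $A=[A]_2(y^2+a_1y+a_0)$. The coefficients of $y^5,y^4,y^3$ in $H$ give
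$$3\Lambda-A'=-5[A]_2(y+a_1),\qquad 5a_0=2c_1,\qquad 2a_1c_1+3c_2=0 .$$

- If $c_1=0$, then $0$ is a root. It is either double, or simple with $\Lambda(0)/A'(0)=-4/3$.
- If $c_1\ne0$, both roots are independent of $t$. If they are distinct, the values of $\Lambda/A'$ at the two roots sum to $\varrho=-1$, so one of them satisfies (12).

This proves the claim.

Suppose $y_0$ satisfies (12). Since $f_0(y_0)=0$, evaluating $(E_0),(E_1),(E_2)$ at $y_0$ gives successively $f_1(y_0)=f_2(y_0)=f_3(y_0)=0$. Then $F$ is reducible, which is impossible.

Suppose $y_0$ is double. Then $(E_0)$ shows that $A$ divides $(\Lambda-A')f_1$. As $\Lambda-A'$ has degree exactly one, $f_1(y_0)=0$. Since $f_0$ has a double root at $y_0$, the curve is singular at $(x,y)=(\infty,y_0)$. This is also impossible.

Hence $u\le g-2$ for $g\ge5$, which gives $q_f\le g/2+1$ for $g=5,6$. For $g\le4$, Torelli's theorem gives $q_f\le g-1\le g/2+1$. ∎
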